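\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}

\title{Nonlinear ablative stabilization of the Rayleigh--Taylor instability for the quasi-isobaric model of Euler equations with thermal conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kull--Anisimov ablation front as a solution of the nonlinear 2d Euler equations with thermal conduction in the quasi-isobaric approximation. The flow takes place in a channel of width $\ell$, with any conduction index $\nu>1$ and any Froude number $Fr$. The fluid is inviscid, and its density goes to $0$ downstream.

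We prove that the linear growth rates govern the nonlinear problem. If there is none, small perturbations give global solutions which converge uniformly to a translate of the front. If there is one of positive real part, the front is nonlinearly unstable.

We then locate the growth rates. With $L_0$ the conduction length, the front is nonlinearly stable whenever $\ell\le\pi L_0\min(1,\sqrt{Fr})$. When $Fr\to0$, that is for strong acceleration, the transition from nonlinear stability to nonlinear instability occurs at
$$\ell\sim\pi L_0(\Lambda_cFr)^{1/3},\qquad \Lambda_c=\frac{16}{5^{5/2}}\,\frac{(2\nu+3)^{2\nu+3}}{(2\nu+2)^{2\nu+2}},$$
and we compute the leading term of the largest growth rate. This proves, for the nonlinear equations, the cutoff law predicted by WKB analysis in the physics literature.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

In inertial confinement fusion, the ablation front is accelerated in the direction which makes it Rayleigh--Taylor unstable. Target design relies on the prediction that the flow through the front suppresses this instability at short wavelengths. The purpose of this paper is to prove this prediction for the nonlinear quasi-isobaric model. We begin with the model and its growth rates, then state the results and describe the steps of the proof.

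\subsection{Physical model}

We use the model of Kull and Anisimov \cite{KA,Kull}, in the form studied by Lafitte \cite{L}. The units are the density, temperature and velocity $V_a$ of the cold fluid, and the conduction length $L_0$. We put $G=1/Fr=gL_0/V_a^2\ge0$. The $x$ axis, with unit vector $e$, points from the cold to the hot side, which is opposite to the convention of \cite{L}. The equations are
\be\label{KA}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\qquad \rho T=1,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla p=G\rho e,\\
\dv(u-T^\nu\nabla T)=0,
\end{array}\right.
\ee
with $\nu>1$. They are set in the channel $\Omega=\R\times(0,\ell)\ni(x,z)$, with $u_2=\partial_zT=0$ on the walls. The ablation front is the stationary solution
\be\label{front}
u_0=T_0e,\qquad \rho_0=1/T_0,\qquad T_0'=(T_0-1)T_0^{-\nu},\qquad T_0>1 .
\ee
One has $T_0-1\sim Ce^x$ at $-\infty$ and $T_0\sim(\nu x)^{1/\nu}$ at $+\infty$. Introduce
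$$\kappa_0=T_0^{\nu+1},\quad r=\sqrt{\kappa_0},\quad h_0=(T_0-1)T_0',\quad w=-\rho_0',\quad m(x)=\int_0^x\rho_0 .$$

We describe a perturbation by the displacement $\eta$ of the isotherms and by a stream function $\chi$ which vanishes on the walls:
\be\label{unk}
\zeta=x-\eta,\qquad T=T_0(\zeta),\qquad u=e+T^\nu\nabla T+v,\qquad v=(\chi_z,-\chi_x).
\ee
With $\kappa=\kappa_0(\zeta)$ and $h=h_0(\zeta)$, the slope of the isotherms and a modified vorticity are
\be\label{defq}
\theta=\zeta_z,\qquad q=T^2\curl(\rho v)-h\zeta_x\theta .
\ee
We extend all functions by reflection to functions on $\R^2$ of period $2\ell$ in $z$. Then $\eta$ is even and $\chi,\theta,q$ are odd. Integrals are taken over $\Omega$.

\subsection{Definition of a linear growth rate}

We show in Section \ref{sder} that the linearized system is
\be\label{lin}
\left\{\begin{array}{l}
\theta_t-\theta_x-\kappa_0\Delta\theta=-\chi_{zz},\\
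-\dv(\rho_0\nabla\chi)=\rho_0^2(q+h_0\theta),\\
q_t+T_0q_x=T_0T_0''\chi_x+(GT_0'-T_0h_0')\theta .
\end{array}\right.
\ee
Put $A_af=-(af')'+k^2af$. The solutions $(q,\theta,\chi)(x)e^{\sigma t}\sin kz$ are given by the fifth order system
\be\label{mode}
\left\{\begin{array}{l}
\sigma\theta-\theta'+\kappa_0A_1\theta=k^2\chi,\\
A_{\rho_0}\chi=\rho_0^2(q+h_0\theta),\\
\sigma q+T_0q'=T_0T_0''\chi'+(GT_0'-T_0h_0')\theta .
\end{array}\right.
\ee
We transpose to these unknowns the notion used in \cite{L}.

\begin{Definition}
A number $\sigma$ with $\Re\sigma\ge0$ is a growth rate for the wave number $k>0$ if (\ref{mode}) has a non-trivial solution such that $\theta,\chi,\chi',\chi''$ tend to $0$ at $\pm\infty$.
\end{Definition}

\subsection{Statement of the results}

Let $[f]=\sup(|f|+r|\nabla f|)$. We measure a perturbation at time $t$ by
\be\label{N}
N(t)=[\eta]+[\eta_t]+[T_0\nabla\eta]+\|q\|_{L^\infty},
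\ee
where at the initial time $\eta_t$ is given by the equations. We measure its non-planar part $U=(q,\theta)$ in the Hilbert space $X$ of odd functions with norm
$$\|U\|^2=\int(\rho_0|q|^2+T_0|\theta|^2)W^2,\qquad W=e^{-\delta m(x)}.$$
Here $\delta>0$ is small and depends only on $\nu$ and $\ell$. If $(\eta,\chi)$ or $(\eta,q)$ is $\eps$ times a smooth pair with compact support in $x$ and the right parity, then $N$ and $\|U\|$ are $O(\eps)$. By a \emph{solution} we mean one for which $N(t)\le\eps_*$, where $\eps_*$ is a small constant depending on $\nu,G,\ell$. These are strong solutions with bounded vorticity, and they are unique (Proposition \ref{loc}).

\begin{theo}\label{NL}
Let $\nu>1$, $G\ge0$ and $\ell>0$.
\begin{enumerate}
\item Assume that no wave number $n\pi/\ell$, $n\ge1$, has a growth rate. There exist $\eps_0,\mu,C>0$ such that every datum of size $\eps=N(0)+\|U(0)\|\le\eps_0$ gives a global solution, with
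$$N(t)\le C\eps,\qquad \|U(t)\|\le C\eps e^{-\mu t}.$$
Moreover, with $x_\infty=\ell^{-1}\int(\rho|_{t=0}-\rho_0)$,
$$\lim_{t\to+\infty}\ \sup_\Omega\big(|T-T_0(x-x_\infty)|+|u-u_0(x-x_\infty)|\big)=0 .$$
\item Assume that some wave number $n\pi/\ell$ has a growth rate of positive real part. There exist a smooth pair $(\eta^\sharp,q^\sharp)$ with compact support in $x$ and constants $c,C>0$ with the following property. For all small $\eps>0$, the solution with datum $\eps(\eta^\sharp,q^\sharp)$ exists up to a time $t_\eps\le C|\ln\eps|$ at which
$$\sup_{x,z,z'}|T(t_\eps,x,z)-T(t_\eps,x,z')|\ge c .$$
\end{enumerate}
\end{theo}

We call the front \emph{nonlinearly stable} when the conclusion of item 1 holds, and \emph{nonlinearly unstable} when that of item 2 holds. To state the result on growth rates, put for $b\ge0$
$$H(b)=\max_{0\le\lambda\le1}(b+\lambda)(1-\lambda^2)^2,\qquad V=\rho_0^{2\nu+2}(1-\rho_0),$$
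$$\Lambda_c=\frac{H(0)}{\max V}=\frac{16}{5^{5/2}}\,\frac{(2\nu+3)^{2\nu+3}}{(2\nu+2)^{2\nu+2}} .$$
Since $H$ is increasing, for $\Lambda>\Lambda_c$ there is a unique $s_*(\Lambda)>0$ such that $\max_x\Lambda V/H(s_*\rho_0)=1$.

\begin{theo}\label{LIN}
Let $\nu>1$.
\begin{enumerate}
\item There is no growth rate if $k\ge\max(1,\sqrt G)$.
\item Let $k\to+\infty$ and $G/k^3\to\Lambda\in[0,+\infty)$. If $\Lambda<\Lambda_c$, there is no growth rate for $k$ large. If $\Lambda>\Lambda_c$, growth rates exist for $k$ large, and $k^{-1}\sup\Re\sigma\to s_*(\Lambda)$.
\end{enumerate}
\end{theo}

In physical units, these two theorems give the following one, which has no spectral assumption.

\begin{theo}\label{CUT}
Let $\nu>1$.
\begin{enumerate}
\item For every Froude number, the front is nonlinearly stable if $\ell\le\pi L_0\min(1,\sqrt{Fr})$.
\item Let $\ell_c=\pi L_0(\Lambda_cFr)^{1/3}$. For each $\eps\in(0,1)$ there exists $Fr_\eps>0$ such that, for $Fr\le Fr_\eps$, the front is nonlinearly stable for all $\ell\le(1-\eps)\ell_c$ and nonlinearly unstable for all $\ell\ge(1+\eps)\ell_c$.
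\end{enumerate}
\end{theo}

For the Spitzer exponent $\nu=5/2$, one finds $\ell_c\approx5.65\,L_0Fr^{1/3}$.

\paragraph{Remark} Theorem \ref{NL} leaves open the case where growth rates exist but are all purely imaginary. We locate the exact threshold only when $Fr\to0$. For the remaining parameters, Theorem \ref{NL} reduces the question to (\ref{mode}). Smallness of the data is presumably necessary, since simulations show that perturbations of finite amplitude can grow beyond the cutoff \cite{Zh}.

\subsection{Earlier work and contents}

Ablative stabilization was predicted by Bodner \cite{Bod}. For (\ref{KA}) it was computed numerically by Kull \cite{Kull}, and by formal asymptotics by Sanz \cite{Sanz} and by Betti, Goncharov and their coauthors. In particular, the $Fr^{1/3}$ law and the WKB analysis of the growth rate at small Froude number are due to \cite{B95,G96}.

The rigorous results that we know on this front are linear. Lafitte \cite{L} computes an Evans function in a regime where $k\to0$ and $G$ is of order $k$, and concludes that there is no growth rate of size $O(\sqrt{Gk})$. Helffer and Lafitte \cite{HL} study large wave numbers by semiclassical methods. We do not use their results, and we claim no novelty for the qualitative absence of growth rates at very large $k$. Linear relaxation in purely thermal models is proved in \cite{CMR,Mon}.

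Nonlinear Rayleigh--Taylor instability is known for the incompressible Euler equations without ablation flow \cite{GH}, also for the density $\rho_0$ \cite{L2}. Fanelli and Liao \cite{FL} solve the inviscid zero Mach number system locally in time, away from vacuum, using the splitting of $u$ in (\ref{unk}). To our knowledge, neither nonlinear stability nor nonlinear instability of (\ref{front}) had been proved, and neither had the cutoff law.

Section \ref{sder} rewrites (\ref{KA}) as a parabolic equation for $\eta$ coupled with a transport equation for $q$. Section \ref{slin} proves Theorem \ref{LIN}. The growth rates are obtained there from a singularity of the limit of a Fredholm determinant, in the spirit of the study of non-normal Toeplitz matrices \cite{SS}.

Section \ref{sest} contains two nonlinear estimates. The first says that the flow carries $U$ away, up to a compact term. It is a damping estimate in the sense used for viscous shocks \cite{MZ}. The second shows that the vorticity left downstream stays small, and that the front drifts by a bounded amount. Section \ref{sproof} proves Theorems \ref{NL} and \ref{CUT}. The local solution is constructed in the Annex, where uniqueness follows the method of Yudovich \cite{Yu}.

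\section{Derivation of the system for the perturbation}\label{sder}

\subsection{Properties of the stationary solution}

From (\ref{front}) we get $0<T_0'\le1$, $T_0'\to0$ at $\pm\infty$, and
\be\label{prof}
\begin{array}{c}
|T_0^{(j+1)}|\le C_jT_0'\rho_0^{j\nu},\qquad h_0\le T_0T_0',\qquad |h_0'|\le CT_0',\\[2pt]
\kappa_0'=(\nu+1)(T_0-1),\qquad \kappa_0w=1-\rho_0,\qquad T_0\le r,\qquad |r'|\le C .
\end{array}
\ee
At $+\infty$, $m$ is of order $x^{1-1/\nu}$, so that
\be\label{km}
\kappa_0\ge c\,(1+\max(m,0))^{(\nu+1)/(\nu-1)} .
\ee
When $|\eta|\le1$, the values of $T_0$ at $\zeta$ and at $x$ are comparable, and so are those of $T_0'$.

\subsection{The nonlinear system}

Write $D_t=\partial_t+u\cdot\nabla$ and $a\times b=a_1b_2-a_2b_1$. The last equation of (\ref{KA}) is built into (\ref{unk}), which reads $u=e+v+(T-1)\nabla\zeta$.

\begin{lemma}
The system (\ref{KA}) is equivalent to
\begin{align}
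\eta_t-\kappa\Delta\eta&=B:=v_1+\eta_x-(v+\nabla\eta)\cdot\nabla\eta,\label{eta}\\
-\dv(\rho\nabla\chi)&=\rho^2(q+h\zeta_x\theta),\label{chi}\\
D_tq&=F:=v\times D_t\nabla T+\Gamma\theta,\label{q}
\end{align}
where $\Gamma=GT_0'(\zeta)-\zeta_xD_th-2hD_t\zeta_x$.
\end{lemma}

\paragraph{Proof} Conservation of mass is $D_tT=T\dv u$. After division by $T_0'(\zeta)$ it becomes
\be\label{zeta}
\zeta_t+(e+v)\cdot\nabla\zeta-|\nabla\zeta|^2=\kappa\Delta\zeta,
\ee
which is (\ref{eta}). Equation (\ref{chi}) is the definition of $q$.

A pressure exists if and only if $\curl(\rho(D_tu-Ge))=0$, that is $D_t(T\curl u)=\nabla T\times(D_tu-Ge)$. The function $Q=T^2\curl(\rho v)$ equals $T\curl u-\nabla T\times(u-e)$. Hence this condition is
$$D_tQ=(u-e)\times D_t\nabla T+GT_z .$$
Finally,
$$(T-1)\nabla\zeta\times D_t\nabla T=h(\zeta_xD_t\theta-\theta D_t\zeta_x)=D_t(h\zeta_x\theta)-\theta(\zeta_xD_th+2hD_t\zeta_x),$$
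which gives (\ref{q}). These computations are valid in the sense of distributions for the regularity (\ref{basic}) below. $\Box$

\medskip
Differentiating (\ref{zeta}) in $z$ gives
\be\label{theta}
\theta_t+(e+v-2\nabla\zeta)\cdot\nabla\theta-\kappa\Delta\theta-\kappa_0'(\zeta)(\Delta\zeta)\theta=-v_z\cdot\nabla\zeta .
\ee
We regard (\ref{chi}), (\ref{q}), (\ref{theta}) as a \emph{linear} system for $(q,\theta,\chi)$ whose coefficients depend on the solution. With the coefficients of the front, it is (\ref{lin}).

\subsection{Behavior of the normal modes at infinity}

\begin{lemma}\label{asym}
Let $(q,\theta,\chi)$ solve (\ref{mode}) with $\Re\sigma\ge0$, and let $k_-=\sqrt{k^2+1/4}-1/2$.
\begin{enumerate}
\item If $q,\theta,\chi$ tend to $0$ at $-\infty$, or are square integrable there, then they and their derivatives are $O(e^{\lambda x})$ at $-\infty$ for every $\lambda<k_-$.
\item If $e^{-2kx/3}(q,\theta,\chi)\in L^2(0,+\infty)$, then $q$, $T_0\chi^{(j)}$ and $T_0\kappa_0\theta^{(j)}$ are bounded on $(0,+\infty)$ for $j\le2$.
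\end{enumerate}
In particular, the hypotheses of items 1 and 2 together characterize the modes of Definition 1.
\end{lemma}

\paragraph{Proof} Solved for $\theta'',\chi'',q'$, the system has bounded coefficients. So, by interpolation, the hypotheses also hold for the derivatives, and $L^2$ bounds give pointwise bounds.

At $-\infty$ the coefficients converge exponentially to those of a triangular system with exponents $-\sigma$, $\pm k$ and $-\frac12\pm\sqrt{\frac14+k^2+\sigma}$. Each solution is asymptotic to a solution of the limit system \cite[Ch.~X]{Har}. The exponents of positive real part have real part at least $k_-$. This proves item 1.

For item 2, put $\Psi=T_0\chi$ and $\Theta=T_0\kappa_0\theta$. Then
$$A_1\Psi=q+o(1)\,(\Psi,\Psi',\Theta),\qquad A_1\Theta=k^2\Psi+o(1)\,(\Theta,\Theta'),$$
where $o(1)$ denotes coefficients which tend to $0$ at $+\infty$. Let $|f|_n=\sup_{x\ge R}|f|/(1+e^{3k(x-n)/4})$, which is finite for all our unknowns. The Green operator of $A_1$ on $(R,+\infty)$ and its derivative are bounded for this norm, uniformly in $n$ and $R$. For $R$ large we deduce $|(\Psi,\Psi',\Theta,\Theta')|_n\le C|q|_n+C_R$.

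Since $\Re\sigma\ge0$, the last equation of (\ref{mode}) gives $|q|'\le CT_0'\rho_0^2\,|(\Psi,\Psi',\Theta)|$. Hence $|q|_n\le C_R+C\rho_0(R)|q|_n$. We fix $R$ large and let $n\to+\infty$. The second derivatives are then bounded by the equations. $\Box$

\section{The linear growth rates}\label{slin}

In this section we drop the index $0$ from the stationary quantities.

\subsection{An energy identity}

We prove item 1 of Theorem \ref{LIN}. Put $\psi=k^2\chi$, $a=1-\rho$, $\alpha=T-1$ and $D=d/dx$. Consider a mode. The first equation of (\ref{mode}) is
\be\label{e1}
\sigma w\theta+A_a\theta=w\psi .
\ee
We eliminate $q=T^2A_\rho\chi-h\theta$ from the third one by means of the identity
$$\rho^2(\sigma+TD)(T^2A_\rho\chi)-\rho T''\chi'=(\sigma A_\rho+A_1D)\chi+k^2Tw\chi .$$
This gives $k^{-2}(\sigma A_\rho+A_1D)\psi+Tw\psi=Gw\theta+\alpha w(\sigma\theta+T\theta')$. By (\ref{e1}) and $\alpha A_a\theta-Tw\alpha\theta'=A_{a\alpha}\theta$, this is
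\be\label{e2}
k^{-2}(\sigma A_\rho+A_1D)\psi+w\psi+A_{a\alpha}\theta=Gw\theta .
\ee

Multiply (\ref{e2}) by $\bar\psi$, and use $\psi=\sigma\theta+w^{-1}A_a\theta$ in the term $\bar\psi A_{a\alpha}\theta$. Add $G\bar\theta$ times (\ref{e1}), integrate over $(-R,R)$ and take the real part. The operator $A_1D$ is skew-symmetric. All boundary terms tend to $0$ by Lemma \ref{asym}, and the terms containing $\Re\sigma$ are non-negative. Letting $R\to+\infty$, we find
\be\label{e3}
\int w|\psi-G\theta|^2+G\int\big(a|\theta'|^2+(k^2a-Gw)|\theta|^2\big)+\mathcal Q\le0,
\ee
where $\mathcal Q=\Re\int w^{-1}A_{a\alpha}\theta\,\overline{A_a\theta}$. Since $a=\kappa w\ge w$, the second integral is non-negative when $k^2\ge G$.

To compute $\mathcal Q$, put $y=\alpha\theta'$ and $Z=A_\alpha\theta=-y'+k^2\alpha\theta$. Then $A_{a\alpha}\theta=aZ-wy$ and $A_a\theta=\rho Z+wy$. Integrating by parts,
\begin{align*}
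\mathcal Q&=\int T^\nu|Z|^2+\Re\int(1-2\rho)Z\bar y-\int w|y|^2\\
&=\int T^\nu|Z|^2-k^2\int\rho^\nu(1-\rho-\rho^2)|\alpha\theta|^2 .
\end{align*}
As $0<\alpha'\le\alpha$, we have $\Re\int Z\alpha\bar\theta\ge(k^2-\frac14)\int|\alpha\theta|^2$. Also $\rho^\nu(1-\rho-\rho^2)\le\frac14$. For $k\ge1$ it follows that
$$\mathcal Q\ge\Big(\big(k^2-\tfrac14\big)^2-\tfrac14k^2\Big)\int|\alpha\theta|^2\ge\tfrac5{16}\int|\alpha\theta|^2 .$$
So (\ref{e3}) forces $\theta=0$, and then $\chi=q=0$. $\Box$

\subsection{Upper bound at large wave number}

Put $\sigma=ks$, $\Lambda_k=G/k^3$, $\partial=k^{-1}D$, and
$$y_1=\rho q,\qquad y_2=k^2\chi,\qquad y_3=k^2\kappa\theta .$$
Since $V=w/\kappa$, the system (\ref{mode}) becomes
\be\label{sc}
\left\{\begin{array}{l}
(s\rho+\partial)y_1=\Lambda_kVy_3+k^{-1}E_1,\\
(1-\partial^2)y_2=y_1+k^{-1}E_2,\\
\big(1-\partial^2+k^{-1}(s/\kappa+\beta\partial)\big)y_3=y_2+k^{-1}E_3 .
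\end{array}\right.
\ee
Here $\beta=(2\kappa'-1)/\kappa$ and
$$E_1=-\rho T'y_1+\frac{\rho T''}{k}\partial y_2-\frac{\rho h'}{k^2\kappa}y_3,\qquad E_2=-\rho T'\partial y_2+\frac{\rho h}{k\kappa}y_3,$$
$$E_3=k^{-1}\big(\kappa(1/\kappa)''+(1/\kappa)'\big)y_3 .$$
The function $\beta$ and the coefficients of the $E_j$ are real, independent of $s$ and $G$, and bounded uniformly for $k\ge1$.

\begin{prop}\label{upper}
Let $s_1\ge0$ and $\eps>0$. There exists $k_0$ such that, if $k\ge k_0$ and $\Lambda_kV\le(1-\eps)H(s_1\rho)$ on $\R$, there is no growth rate with $\Re s\ge s_1$.
\end{prop}

\paragraph{Proof} The maximum defining $H(b)$ is attained at $\lambda_b=(\sqrt{4b^2+5}-2b)/5\in(0,5^{-1/2}]$. Let $\lambda(x)=\lambda_{s_1\rho(x)}$, $\varphi=\exp(k\int_0^x\lambda)$ and $\varphi_j=(1-\lambda^2)^{3-j}\varphi$. Then $\partial^i\varphi_j=(\lambda^i+O(1/k))\varphi_j$ for $i=1,2$.

Consider a mode with $\Re s\ge s_1$. For $k$ large, Lemma \ref{asym} shows that $|y_j|/\varphi_j$ tends to $0$ at $\pm\infty$. Let $M_j$ be its maximum and $M=M_1+M_2+M_3$. The second equation and interpolation on intervals of length $1/k$ give $|\partial y_2|\le CM\varphi$. Hence $|E_j|\le CM\varphi$.

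If $M_j>0$, multiply the $j$-th equation by $\bar y_j/|y_j|$, take the real part, and evaluate at a point where $M_j$ is attained. At such a point,
$$\partial|y_j|=M_j\partial\varphi_j,\qquad \Re(\bar y_j\partial^2y_j)/|y_j|\le\partial^2|y_j|\le M_j\partial^2\varphi_j .$$
Using $(s_1\rho+\lambda)(1-\lambda^2)^2=H(s_1\rho)$ and $\Re s\ge s_1$, we obtain
$$M_1\le(1-\eps)M_3+CM/k,\qquad M_2\le M_1+CM/k,\qquad M_3\le M_2+CM/k .$$
Thus $M=0$ for $k$ large. $\Box$

\medskip
Taking $s_1=0$ proves item 2 of Theorem \ref{LIN} for $\Lambda<\Lambda_c$. Taking $s_1>s_*(\Lambda)$ proves the upper bound for $\Lambda>\Lambda_c$. The next proposition completes the proof.

\subsection{Existence of growth rates}

\begin{prop}\label{lower}
Let $k\to+\infty$, $\Lambda_k\to\Lambda>\Lambda_c$, and $0<s_1<s_*(\Lambda)$. For $k$ large there is a growth rate with $\Re s>s_1$.
\end{prop}

\paragraph{Proof} Assume that this fails along a subsequence.

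\paragraph{First step: a determinant.} We work in $\mathcal H=L^2(\R,e^{-kx}dx)$. Let $\cG=(1-\partial^2)^{-1}$ and $J_s=(s\rho+\partial)^{-1}$. Their kernels are
$$k\gamma(k(x-x')),\quad\gamma(y)=\tfrac12e^{-|y|},\qquad\mbox{and}\qquad k\,e^{-ks\int_{x'}^x\rho}\,1_{x>x'} .$$
The operators $\cG$, $\partial\cG$ and $J_s$ are bounded uniformly for $k\ge1$ and $\Re s\ge0$. The Hilbert--Schmidt norm of $V\cG$ is $O(\sqrt k)$.

Put $\cK_s^0=\Lambda_kV\cG^2J_s$. For $y=J_sf$ we have $\Re s\,\|\rho^{1/2}y\|^2+\frac12\|y\|^2\le\|f\|\|y\|$. Moreover $V\cG^2T^{1/2}$ is uniformly bounded, because $V\le\rho$ and $T(x')\le T(x)(1+|x-x'|)$. So there exists $s_2>s_*(\Lambda)$, independent of $k$, such that $\|\cK_s^0\|\le\frac14$ for $\Re s\ge s_2$. Let
$$\mathcal O=\{\Re s>s_1,\ |s|<s_2+1\}.$$

For $s\in\mathcal O$ and $k$ large, replace $\Lambda_kVy_3$ by a given $f\in\mathcal H$ in (\ref{sc}). A Neumann series solves this system and gives $y_3=\cG(\cG J_s+k^{-1}\mathcal B_s)f$, where $\mathcal B_s$ is holomorphic in $s$ and uniformly bounded. Hence $\Lambda_kVy_3=\cK_sf$, with
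\be\label{HS}
\|\cK_s\|\le C,\qquad \|\cK_s\|_{HS}\le C\sqrt k,\qquad \|\cK_s-\cK^0_s\|_{HS}\le C/\sqrt k .
\ee
By Lemma \ref{asym}, a non-zero solution of $f=\cK_sf$ gives a growth rate $ks$. So the regularized determinant $\det_2(I-\cK_s)$ does not vanish in $\mathcal O$.

Let $\Phi_k=-k^{-1}\ln\det_2(I-\cK_s)$, with the branch such that
\be\label{ser}
\Phi_k(s)=\sum_{n\ge2}\frac{\tr\cK_s^n}{nk}\qquad\mbox{for }\Re s>s_2 .
\ee
For these $s$ we have $\|\cK_s\|\le\frac12$ when $k$ is large, so the $n$-th term is at most $C2^{-n}$. The inequality $|\det_2(I-\cK)|\le\exp(\frac12\|\cK\|_{HS}^2)$ (see \cite{Si}) gives $\Re\Phi_k\ge-C$ in $\mathcal O$. Thus $(\Phi_k)$ is a normal family, and a subsequence converges to a function $\Phi$ holomorphic in $\mathcal O$.

\paragraph{Second step: the limit.} For fixed $n\ge2$, (\ref{HS}) gives $\tr\cK_s^n=\tr(\cK_s^0)^n+O(1)$. Write the last trace as a cyclic integral of the kernels, and substitute $x_i=x+\tau_i/k$ in all variables but the first. Let $j_b(y)=e^{-by}1_{y>0}$ and
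$$I_n(b)=(\gamma*\gamma*j_b)^{*n}(0)=\int_0^{+\infty}e^{-by}\frac{y^{n-1}}{(n-1)!}\,\gamma^{*2n}(y)\,dy .$$
For $s$ real, the integrand is at most $C^nV(x)$ times the integrand of the convolution $I_n(0)<+\infty$, and $V\in L^1$. Dominated convergence gives
\be\label{Phi}
\Phi(s)=\sum_{n\ge2}\frac1n\int_\R(\Lambda V(x))^nI_n(s\rho(x))\,dx\qquad(s_2<s<s_2+1).
\ee

\paragraph{Third step: the contradiction.} The right hand side of (\ref{Phi}) is the Laplace transform of a positive measure on $[0,+\infty)$. By Landau's theorem \cite[Ch.~II, Thm.~5b]{Wi}, the abscissa of convergence of such a transform, if finite, is a singular point. As $\Phi$ is holomorphic in $\mathcal O$, the series (\ref{Phi}) converges for every $s>s_1$.

On the other hand, $H(b)e^{-\lambda_by}(\gamma*\gamma*j_b)(y)$ is a bounded probability density with finite variance. Its mean is zero, because $\lambda_b$ is a critical point of $(b+\lambda)(1-\lambda^2)^2$. The local central limit theorem gives $I_n(b)\sim c_b\,n^{-1/2}H(b)^{-n}$ with $c_b>0$. For $s_1<s<s_*(\Lambda)$ we have $\Lambda V>H(s\rho)$ on an interval, and the series diverges at each point of this interval. This is a contradiction, and Theorem \ref{LIN} is proven. $\Box$

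\section{Estimates for the nonlinear system}\label{sest}

From now on, constants may depend on $\nu,G,\ell$. We denote by $|g|_p$ the supremum of the $L^p$ norms of $g$ on discs of radius $1$.

\subsection{The elliptic and parabolic tools}

A weight $\omega(x)>0$ is \emph{admissible} if $\omega(x)\le C\omega(x')e^{2\delta|x-x'|}$. All the weights $T_0^j$ and $T_0^jW$ are admissible.

\begin{lemma}\label{ell}
Let $\delta$ be small, $\omega$ admissible, and $|\eta|+|\nabla\eta|\le1$. Let $\|\cdot\|_*$ be the norm of $L^2(\Omega)$ or $|\cdot|_p$, with $2\le p<\infty$. For an odd right hand side, the equation $-\dv(\rho\nabla\chi)=f+\dv\vec f$ has an odd solution such that
$$\|\omega\rho_0(\chi,\nabla\chi)\|_*\le C\|\omega(f,\vec f)\|_*,\qquad \|\omega\rho_0\nabla^2\chi\|_*\le C\|\omega f\|_*\quad\mbox{if }\vec f=0 .$$
It is unique in the class $e^{-3\delta|x|}\nabla\chi\in L^2$. The same holds, with $\rho$ and $\rho_0$ replaced by $1$, for functions of zero mean in $z$.
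\end{lemma}

\paragraph{Proof} Multiply by $\chi e^{-8\delta|x-j|}$ and use the Poincar\'e inequality in $z$. For $\delta$ small,
$$\int\rho_0|\nabla\chi|^2e^{-8\delta|x-j|}\le C\int T_0|(f,\vec f)|^2e^{-8\delta|x-j|} .$$
This gives uniqueness, and existence by exhaustion. Let $\Omega_j=\Omega\cap\{|x-j|<1\}$. As $T_0(i)\le T_0(j)(1+|i-j|)$,
$$\rho_0(j)^2\|\nabla\chi\|^2_{L^2(\Omega_j)}\le C\sum_ie^{-7\delta|i-j|}\|(f,\vec f)\|^2_{L^2(\Omega_i)} .$$
We conclude by interior $L^p$ estimates, since $\nabla\ln\rho$ is bounded. $\Box$

\begin{lemma}\label{par}
Let $|\eta|+|\eta_t|+|\nabla\eta|\le1$, $|b|\le Cr$, and $\mathcal L=\partial_t-\kappa\Delta+b\cdot\nabla$.
\begin{enumerate}
\item Bounded solutions of $\mathcal Lf=g$ obey the maximum principle. This only requires $\kappa$ to be comparable to $\kappa_0$.
\item Let $\mathcal Lf=g$ for $t_0-\tau<t\le t_0$, and put $\mathbf y=(x-x_0,z-z_0)/r(x_0)$. There is $c_0>0$ such that, for $|\mathbf y|<c_0$ and $t_0-\tau/2<t\le t_0$, the functions $f$ and $\nabla_{\mathbf y}f$ are H\"older continuous, with exponent $1/2$ in $\mathbf y$ and $1/4$ in $t$. Their norms are at most $C_\tau(\sup|f|+\sup_t|g|_8)$.
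\item For $\tau$ small, the Cauchy problem on $[0,\tau]$ has a unique bounded solution, and
$$\sup_t[f]\le C[f(0)]+C\tau^{1/4}\sup_t|g|_8 .$$
\end{enumerate}
\end{lemma}

\paragraph{Proof} Item 1 follows from the barrier $e^{Ct}(1+x^2)$, since $r\le C(1+|x|)$.

As $r$ is Lipschitz, $\mathcal L$ is uniformly parabolic in the variables $(t,\mathbf y)$ for $|\mathbf y|<2c_0$, with Lipschitz leading coefficient and bounded drift. As $r\ge1$, the $L^8$ norm of $g$ in $\mathbf y$ is at most $C|g|_8$. Item 2 is then the interior $W^{2,1}_8$ estimate followed by the parabolic Sobolev embedding \cite[Chs.~II and IV]{LSU}.

For item 3, suppose first that $f(0)=0$, and extend $f$ and $g$ by $0$ to $t<0$. Item 2 gives $\sup[f]\le C\tau^{1/4}(\sup|f|+\sup|g|_8)$, and we absorb $\sup|f|$. Suppose next that $g=0$. For $M$ large, $(|\mathbf y|^2+Mt)^{1/2}$ is a supersolution on $|\mathbf y|<2c_0$, $t\le1$. Together with item 1, this gives
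$$|f-f(0,x_0,z_0)|\le C[f(0)](|\mathbf y|^2+t)^{1/2}.$$
The interior estimate at scale $\sqrt t$ then gives $r|\nabla f|\le C[f(0)]$. Existence follows by exhaustion when $g$ is bounded, and by approximation in general. $\Box$

\subsection{Consequences of the smallness of $N$}

Let $N=N(t)\le\eps_*$. By (\ref{prof}) and (\ref{N}), we have $T_0|\nabla\eta|+T_0|\nabla^2\eta|+|\nabla\eta_t|\le CN$. Lemma \ref{ell} applied to (\ref{chi}) gives
\be\label{basic}
|T_0(\chi,\nabla\chi,\nabla^2\chi)|_8\le CN,\qquad |\chi|+|v|\le CN\rho_0 .
\ee
Hence $|u-T_0e|+|D_t\nabla\zeta|\le CN$, and $\nabla(u-v)$ and $\dv u$ are bounded. Moreover $|D_t\nabla T|\le CT_0'$ and $|\Gamma|\le CT_0T_0'$, so that
\be\label{F}
|F|\le CT_0'(|v|+T_0|\theta|).
\ee
The DiPerna--Lions theory \cite{DL} applies to $u$. It gives existence, uniqueness, renormalization and comparison for bounded solutions of (\ref{q}).

Next, $\partial_t(\rho^2q)=-\dv(\rho^2qu)+q\dv(\rho^2u)+2\rho\rho_tq+\rho^2F$. So the time derivative of (\ref{chi}) has the form $-\dv(\rho\nabla\chi_t)=f+\dv\vec f$ with $|f|+|\vec f|\le CN\rho_0$. Lemma \ref{ell} gives
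\be\label{vt}
|v_t|_8\le CN,\qquad\mbox{hence}\qquad |B|+|B_t|_8+|T_0\nabla B|_8\le CN .
\ee
Differentiating (\ref{eta}), we find that $f=\eta_t$ and $f=T_0\partial_j\eta$ solve respectively
\be\label{der}
\begin{array}{l}
f_t-\kappa\Delta f=B_t+\kappa^{-1}\kappa_t(\eta_t-B),\\[3pt]
f_t-\kappa\Delta f+2\kappa\rho_0T_0'f_x=T_0\partial_jB+T_0\kappa^{-1}\partial_j\kappa\,(\eta_t-B)+\kappa(2\rho_0^2T_0'^2-\rho_0T_0'')f .
\end{array}
\ee
The drift is $O(r)$, and the right hand sides are $O(N)$ in the norm $|\cdot|_8$.

The following proposition is proved in the Annex.

\begin{prop}\label{loc}
There exist $\tau_0,C_0>0$ such that every datum with $N(0)\le\eps_*/C_0$ gives a solution on $[0,\tau_0]$ with $N(t)\le C_0N(0)$. Two solutions with the same datum coincide.
\end{prop}

\subsection{Damping of the non-planar part}

Fix a compact injective operator $K$ on $X$, and put
$$\cD=\int\kappa_0T_0|\nabla\theta|^2W^2\ \ge\ \frac{\pi^2}{\ell^2}\int\kappa_0T_0|\theta|^2W^2 .$$

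\begin{prop}\label{damp}
There exist $\eps_1,c,C>0$ such that every solution with $N\le\eps_1$ on $[0,t]$ and $U(0)\in X$ satisfies
\be\label{LY}
\|U(t)\|^2+\int_0^te^{-c(t-s)}\cD\,ds\le Ce^{-ct}\|U(0)\|^2+C\int_0^te^{-c(t-s)}\|KU(s)\|^2ds .
\ee
In particular $\|U(t)\|\le Ce^{Ct}\|U(0)\|$. The same holds for the solutions of (\ref{lin}).
\end{prop}

\paragraph{Proof} Lemma \ref{ell} with $\omega=T_0^{3/2}W$ gives
\be\label{vX}
\int T_0(\chi^2+|v|^2+|\nabla v|^2)W^2\le C\int(\rho_0q^2+T_0'^2T_0\theta^2)W^2\le C\|U\|^2 .
\ee

We have $\partial_t(\rho q^2)+\dv(\rho q^2u)=2\rho qF$ and $u\cdot\nabla W=-\delta\rho_0u_1W$, with $\rho_0u_1\ge\frac12$. By (\ref{F}),
$$\frac d{dt}\int\rho q^2W^2+\frac\delta2\int\rho q^2W^2\le C\int T_0'^2(\rho_0|v|^2+T_0\theta^2)W^2 .$$

Now multiply (\ref{theta}) by $T_0W^2\theta$. Its drift is $-e+O(N)$, and its coefficient of order zero is $O(N)$. The logarithmic derivatives of $T_0W^2$ and $\kappa T_0W^2$ are $O(T_0'+\delta)$. For $\delta$ and $\eps_1$ small, using (\ref{vX}) for the right hand side, we get
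$$\frac d{dt}\int T_0\theta^2W^2+c\cD\le C\int\rho q^2W^2+C\int T_0'\kappa_0T_0\theta^2W^2 .$$

Add a small multiple of this inequality to the previous one. We obtain a quantity $E$, equivalent to $\|U\|^2$, such that
$$E'+c(E+\cD)\le C\int T_0'(T_0|v|^2+\kappa_0T_0\theta^2)W^2 .$$
As $T_0'\to0$ at $\pm\infty$, the part $|x|>R$ of the integral is absorbed for $R$ large. It remains to show that, for each $\eps'>0$ and for $\eps_1$ small,
$$\int_{|x|<R}(|v|^2+\theta^2)\le\eps'(\|U\|^2+\cD)+C_{\eps'}\|KU\|^2 .$$
If this fails, there is a sequence with $N\to0$, along which, after normalization, $\|U\|^2+\cD=1$, $KU\to0$, and the left hand side is at least $\eps'$. Then $U\to0$ weakly. By (\ref{vX}), (\ref{chi}) and the uniqueness in Lemma \ref{ell}, $\chi\to0$ weakly in $H^2_{loc}$. Also $\theta\to0$ weakly in $H^1_{loc}$. Rellich's theorem gives a contradiction. This proves (\ref{LY}).

To justify the computation, perform it first with $W_n=\min(W,W(-n)e^{\delta(x+n)})$, for which all the integrals converge. It gives $E'+c\cD\le CE$ uniformly in $n$. Hence $\|U\|$ is locally bounded and $\cD$ is locally integrable in time. $\Box$

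\subsection{Uniform estimate of the solution}

The norm $\|U\|$ sees neither the mean of $\eta$ nor the vorticity far downstream. We now control both. Write $\eta=\bar\eta+\eta_{\neq}$, where the bar denotes the mean in $z$, and put
$$Y=|\chi|+|v|+|\eta_{\neq}|+|\nabla\eta_{\neq}|,\qquad \Xi(t)=N(t)\sup_\Omega\kappa_0^{-1}T_0Y .$$

\begin{prop}\label{unif}
For each $\mu>0$ there exist $\eps_\mu,C>0$ with the following property. Assume that, for some $t_1$ and $A$, a solution satisfies
$$N(t)\le\eps_\mu,\qquad\|U(t)\|\le Ae^{-\mu|t-t_1|}\qquad\mbox{on }[0,t_*].$$
Then $\cN:=\sup_{[0,t_*]}N\le C(N(0)+A)$, and $\int_0^{t_*}\Xi\,dt\le C\cN(\cN+A)$.
\end{prop}

\paragraph{Proof} Below, $\eps'>0$ is arbitrary, and suprema are taken over $[0,t_*]\times\Omega$.

\paragraph{First step: reduction to $\sup|\eta|$ and $\sup|q|$.} For $t\le\tau_0$ we use Proposition \ref{loc}. For $t\ge\tau_0$, item 2 of Lemma \ref{par} applies to (\ref{eta}) and (\ref{der}). In the variables $(t,\mathbf y)$, the functions $\eta$, $\eta_t$, $T_0\nabla\eta$ and their gradients have H\"older norms at most $C\cN$. Interpolation gives first
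$$[\eta]+\sup_\Omega|\eta_t|\le\eps'\cN+C_{\eps'}\sup|\eta| .$$
Since $T_0|\nabla\eta|\le[\eta]$, a second interpolation gives a bound of the same form for $[\eta_t]+[T_0\nabla\eta]$. Hence
\be\label{s1}
\cN\le C\big(N(0)+\sup|\eta|+\sup|q|\big).
\ee

\paragraph{Second step: the non-planar part.} By (\ref{eta}), $|\Delta\eta|\le CN/\kappa_0$. The last assertion of Lemma \ref{ell} and (\ref{basic}) give
\be\label{Ya}
|\eta_{\neq}|+|\nabla\eta_{\neq}|\le CN/\kappa_0,\qquad Y\le CN\rho_0 .
\ee
On each $\Omega_j$, the pair $(\chi,\eta_{\neq})$ is bounded by $CN$ in $W^{2,8}$ and by $C\|U\|/W(j)$ in $L^2$. So there is $\vartheta\in(0,1)$ such that
\be\label{Yb}
Y\le CN^{1-\vartheta}(e^{\delta m}\|U\|)^\vartheta .
\ee
Using (\ref{Ya}) for $x$ large and (\ref{Yb}) elsewhere, we get
\be\label{s2}
\sup Y\le\eps'\cN+C_{\eps'}A .
\ee
Now use (\ref{Yb}) where $\delta m\le\mu|t-t_1|/2$, and (\ref{Ya}) with (\ref{km}) elsewhere. This gives
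$$\Xi(t)\le C_\mu\,\cN(\cN+A)\,(1+|t-t_1|)^{-(\nu+1)/(\nu-1)} ,$$
and the exponent is larger than $1$. The bound on $\int\Xi$ follows.

\paragraph{Third step: the vorticity.} As $\rho_0u_1\ge\frac12$, the function $N(0)+2\int_{-\infty}^x\rho_0\sup_{t,z}|F|\,dx'$ is a supersolution of (\ref{q}), and its opposite is a subsolution. By (\ref{F}) and (\ref{Ya}),
$$\rho_0|F|\le CT_0'\min(Y,\cN\rho_0^2).$$
Splitting the integral at a large $R$ and using (\ref{s2}), we obtain
\be\label{s3}
\sup|q|\le N(0)+C\rho_0(R)\cN+CT_0(R)\sup Y\le N(0)+\eps'\cN+C_{\eps'}A .
\ee

\paragraph{Fourth step: the position of the front.} Since $\bar v_1=0$, the mean of (\ref{eta}) is
$$\bar\eta_t+(\bar\eta_x-1)\bar\eta_x-\bar\kappa\,\bar\eta_{xx}=-\overline{(v+\nabla\eta_{\neq})\cdot\nabla\eta_{\neq}}+\overline{(\kappa-\bar\kappa)\Delta\eta} .$$
We have $|\kappa-\bar\kappa|\le CT_0\sup_z|\eta_{\neq}|$. So, by (\ref{Ya}), the right hand side is at most $C\Xi(t)$. The maximum principle gives
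$$\sup|\bar\eta|\le N(0)+C_\mu\eps_\mu(\cN+A).$$
We insert this inequality, (\ref{s2}) and (\ref{s3}) in (\ref{s1}), and take $\eps'$ and $\eps_\mu$ small. $\Box$

\section{Nonlinear stability and instability}\label{sproof}

\subsection{The linearized flow}

We also require $\delta<\sqrt{\pi^2/\ell^2+1/4}-1/2$.

\begin{lemma}\label{sg}
The system (\ref{lin}) defines a strongly continuous semigroup $S(t)$ on $X$. The spectrum of its generator in $\Re\sigma\ge0$ consists of finitely many eigenvalues of finite multiplicity, which are the growth rates for the wave numbers $n\pi/\ell$. On the complementary spectral subspace, $S(t)$ decays exponentially.
\end{lemma}

\paragraph{Proof} The operator $-T_0\partial_x=-\partial_m$ generates translations. The operator $\kappa_0\Delta+\partial_x$ is defined by a form on $\{\cD<\infty\}$ which is continuous and, up to a shift, coercive. By (\ref{vX}), the other terms of (\ref{lin}) are bounded on $X$. This defines $S(t)$. It also shows that weak solutions with $\|U\|\in L^\infty$ and $\cD\in L^1$ are unique.

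If $U_n\to0$ weakly and $\|U_n\|=1$, then $KS(s)U_n\to0$ for each $s$. So (\ref{LY}) gives $\limsup\|S(t)U_n\|^2\le Ce^{-ct}$. Hence the distance from $S(t)$ to the compact operators is less than $1$ for $t$ large, that is, $S$ is quasi-compact. The spectral decomposition is then \cite[Thm.~V.3.7]{EN}.

The Fourier coefficients in $z$ of an eigenvector solve (\ref{mode}). They satisfy the hypotheses of Lemma \ref{asym}, because $m=o(x)$ at $+\infty$. Conversely, by Lemma \ref{asym} and the choice of $\delta$, a mode belongs to $X$, has $\cD<\infty$, and is therefore an eigenvector. $\Box$

\begin{lemma}\label{approx}
Consider a sequence of solutions on $[0,\tau]$ with $\sup N\to0$ and $0<\|U^n(0)\|<\infty$. A subsequence of $U^n(t)/\|U^n(0)\|$ converges weakly in $X$, uniformly in $t$, to $S(t)U^\infty$, where $U^\infty$ is the weak limit of the normalized data.
\end{lemma}

\paragraph{Proof} The normalized functions solve the linear system (\ref{chi}), (\ref{q}), (\ref{theta}), whose coefficients converge in $L^\infty_{loc}$ to those of (\ref{lin}). By Proposition \ref{damp} and (\ref{vX}), $\|U\|$ is bounded, $\cD$ is bounded in $L^1$, and $\chi$ is bounded in $H^2_{loc}$. The equations make $U$ weakly equicontinuous in time. Any limit is a weak solution of (\ref{lin}), hence equals $S(t)U^\infty$. $\Box$

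\medskip
Arguing by contradiction, we deduce the following. Given $\tau$, $\eps'>0$ and a compact operator $K'$, every solution with $N$ small enough on $[0,\tau]$ satisfies
\be\label{weak}
\sup_{0\le t\le\tau}\|K'(U(t)-S(t)U(0))\|\le\eps'\|U(0)\| .
\ee
Insert this in (\ref{LY}), with $K'=K$ and $\eps'=e^{-c\tau/4}$. For $N$ small enough, depending on $\tau$, we get
\be\label{key}
\|U(\tau)\|\le C_1\sup_{0\le s\le\tau}e^{-c(\tau-s)/4}\|S(s)U(0)\|,
\ee
where $C_1$ \emph{does not depend on} $\tau$. The system being autonomous, these estimates hold on every interval of length $\tau$.

\subsection{Stability}

Assume that there is no growth rate. Then $S(t)$ decays exponentially. We fix $\tau$ so large that (\ref{key}) gives $\|U(\tau)\|\le\frac12\|U(0)\|$. Consequently there are $\eps_2,\mu>0$ such that, if $N\le\eps_2$ on $[0,t_*]$, then $\|U(t)\|\le C\eps e^{-\mu t}$ on this interval. We may assume $\eps_2\le\min(\eps_\mu,\eps_*)$. Proposition \ref{unif} then gives $N\le C\eps$ on $[0,t_*]$, with $C$ independent of $t_*$.

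If $C_0C\eps\le\eps_2$, Proposition \ref{loc} extends the solution to $[0,t_*+\tau_0]$ with $N\le\eps_2$. By induction, the solution is global and satisfies the two estimates of Theorem \ref{NL}. Moreover $\Xi\in L^1(0,+\infty)$.

It remains to prove the convergence. Conservation of mass reads
\be\label{mass}
\rho_t+\dv(\rho v)=\dv\big((1-\rho)\nabla\eta\big).
\ee
The fluxes $\overline{\rho v_1}$ and $\overline{(1-\rho)\eta_x}$ tend to $0$ at $\pm\infty$, and $|\rho-\rho_0|\le Cw\in L^1$. So $\int(\rho-\rho_0)$ is constant, equal to $\ell x_\infty$.

Let $\mathcal E=\int_0^\eta y\,w(x-y)\,dy\ge0$. Then $\eta\rho_t=\partial_t\mathcal E$ and $\eta\,v\cdot\nabla\rho=v\cdot\nabla\mathcal E-v_1(\rho-\rho_0)$. Multiplying (\ref{mass}) by $\eta$ and using (\ref{Ya}), we get
$$\frac d{dt}\int\mathcal E+\int(1-\rho)|\nabla\eta|^2=\int v_1\rho=\int w(\zeta)\chi\theta\le C\Xi(t).$$
Hence $(1-\rho)|\nabla\eta|^2$ is integrable on $(0,+\infty)\times\Omega$. As $\nabla\eta$ is Lipschitz in $(t,x,z)$, it tends to $0$ locally uniformly. Every limit point of $\eta(t)$ is thus a constant $x_1$. Since $\int_\R(\rho_0(x-x_1)-\rho_0(x))dx=x_1$, conservation of mass gives $x_1=x_\infty$.

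Finally $|T-T_0(x-x_\infty)|\le CT_0'|\eta-x_\infty|$, and
$$u-u_0(x-x_\infty)=(T-T_0(x-x_\infty))e+v-(T-1)\nabla\eta .$$
The functions $T_0'$ and $(T_0-1)/r$ tend to $0$ at $\pm\infty$, and $v\to0$ uniformly by (\ref{Ya}) and (\ref{Yb}). So both differences tend to $0$ uniformly on $\Omega$. Item 1 of Theorem \ref{NL} is proven. $\Box$

\subsection{Instability}

Let $P\ne0$ be the spectral projection associated with the eigenvalues of positive real part. It has finite rank. By Lemma \ref{sg}, $S(t)(I-P)$ grows at most polynomially. So there are $\mu_1,C>0$ such that, for $0\le s\le\tau$,
$$\|PU\|\le Ce^{-2\mu_1\tau}\|S(\tau)PU\|,\qquad \|S(s)U\|\le C\|S(\tau)PU\|+Ce^{\mu_1\tau}\|U\| .$$
By density, there is a real smooth pair $(\eta^\sharp,q^\sharp)$, with compact support in $x$, such that $U^\sharp=(q^\sharp,-\eta^\sharp_z)$ satisfies $PU^\sharp\ne0$.

\paragraph{An invariant cone.} Let $L\ge\|U^\sharp\|/\|PU^\sharp\|$, and consider the cone $\|U\|\le L\|PU\|$. For $\tau$ large, depending on $L$, every element of the cone satisfies $e^{\mu_1\tau}\|U\|\le\|S(\tau)PU\|$.

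Suppose that $U(0)$ is in the cone, and that $N\le\eps_2$ on $[0,\tau]$ with $\eps_2$ small. Then (\ref{key}) gives $\|U(\tau)\|\le C_2\|S(\tau)PU(0)\|$, with $C_2$ independent of $L$ and $\tau$. For $\tau$ large, (\ref{weak}) with $K'=P$ and $\eps'=1$ gives
$$\|PU(\tau)\|\ge\tfrac12\|S(\tau)PU(0)\|\ge2\|PU(0)\| .$$
We choose $L\ge2C_2$, then $\tau$, then $\eps_2$. Then $U(\tau)$ is again in the cone, and $\|PU\|$ has at least doubled.

Decreasing $\eps_2$, we also have, for some $c_1>0$,
\be\label{osc}
\sup_{0\le t\le\tau}\ \sup_{x,z,z'}|T(t,x,z)-T(t,x,z')|\ge c_1\|U(0)\| .
\ee
Otherwise Lemma \ref{approx} would give a solution $S(t)U^\infty$ of (\ref{lin}) with $\|PU^\infty\|\ge1/L$ and $\theta=0$ on $[0,\tau]$. But $\theta=0$ in (\ref{lin}) implies $\chi=0$, and then $q=0$.

\paragraph{End of the proof.} Take the datum $\eps(\eta^\sharp,q^\sharp)$. Then $N(0)\le C\eps$ and $U(0)=\eps U^\sharp$. Put $a_n=\|PU(n\tau)\|$ and $\mu=\tau^{-1}\ln2$, and assume $\eps_2\le\min(\eps_\mu,\eps_*)$.

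If $N\le\eps_2$ on $[0,t_*]$, with $n\tau\le t_*\le(n+1)\tau$, the cone property and Proposition \ref{damp} give $\|U(t)\|\le Ca_ne^{-\mu|t-n\tau|}$ on $[0,t_*]$. By Proposition \ref{unif}, $N\le C(\eps+a_n)$ on this interval.

Fix $\eps_3>0$ with $2C_0C\eps_3\le\eps_2$, and let $\eps$ be so small that $\eps,a_0\le\eps_3$. As long as $a_n\le\eps_3$, Proposition \ref{loc} extends the solution up to $(n+1)\tau$ with $N\le\eps_2$. Since $a_{n+1}\ge2a_n$, there is $n\le C|\ln\eps|$ such that $a_n\le\eps_3<a_{n+1}$. By Proposition \ref{damp}, $\|U(n\tau)\|\ge c\,\eps_3$. We conclude by applying (\ref{osc}) on $[n\tau,(n+1)\tau]$. Theorem \ref{NL} is proven. $\Box$

\subsection{The cutoff}

We prove Theorem \ref{CUT}. Under the assumption of item 1, every $k=n\pi/\ell$ satisfies $k\ge\max(1,\sqrt G)$. We apply Theorem \ref{LIN}, then Theorem \ref{NL}.

For item 2, let $k_c=\pi/\ell_c=(G/\Lambda_c)^{1/3}$, which tends to $+\infty$ with $G$. If $\ell\le(1-\eps)\ell_c$, every $k=n\pi/\ell$ satisfies $k\ge k_c$ and $G/k^3\le(1-\eps)^3\Lambda_c$. By Proposition \ref{upper}, there is no growth rate for $G$ large.

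If $\ell\ge(1+\eps)\ell_c$, let $k$ be the largest multiple of $\pi/\ell$ not exceeding $k_c/(1+\eps)$. Then
$$(1+\eps)^3\Lambda_c\le G/k^3\le8(1+\eps)^3\Lambda_c .$$
By Proposition \ref{lower} and the compactness of this interval, $k$ has a growth rate of positive real part for $G$ large, uniformly in $\ell$. Theorem \ref{NL} gives the conclusion in both cases. $\Box$

\section{Annex: construction of the local solution}

We prove Proposition \ref{loc}.

\paragraph{Existence} Let $\eps=N(0)$, and let $\chi^0$ be given by (\ref{chi}) at $t=0$. Let $\mathcal C$ be the set of pairs $(\hat\eta,\hat\chi)$ on $[0,\tau]$, even and odd respectively, which take the initial values $(\eta^0,\chi^0)$ and satisfy
$$[\hat\eta]+[\hat\eta_t]+[T_0\nabla\hat\eta]\le M_1\eps,\qquad |T_0(\hat\chi,\nabla\hat\chi,\nabla^2\hat\chi)|_8\le M_2\eps,\qquad |\nabla\hat\chi_t|_8\le M_3\eps .$$
Here $M_1\le M_2\le M_3$ are large and $M_3\eps\le\eps_*$. This set is convex, and contains the pair which is constant in time. It is compact for the locally uniform convergence of the functions and of their space gradients.

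Given $(\hat\eta,\hat\chi)\in\mathcal C$, we compute from it $\kappa,\rho,u,B,F$ and $h\zeta_x\theta$. We then solve the linear equations (\ref{eta}) for $\eta$, (\ref{q}) for $q$, and (\ref{chi}) for $\chi$.

To construct $\eta$, solve by Lemma \ref{par} the first equation of (\ref{der}), with $f$ in place of $\eta_t$ and with datum $\kappa\Delta\eta^0+B(0)$. Put $\eta=\eta^0+\int_0^tf$. The function $\kappa^{-1}(f-B)-\Delta\eta$ is independent of $t$ and vanishes at $t=0$. So $\eta$ solves (\ref{eta}).

Lemma \ref{par} applied to both equations (\ref{der}), and then (\ref{F}), give
$$[\eta]+[\eta_t]+[T_0\nabla\eta]\le C\eps+C\tau^{1/4}M_3\eps,\qquad \|q\|_{L^\infty}\le\eps+C\tau M_2\eps .$$
When $\|q\|_{L^\infty}\le2\eps$, the proofs of (\ref{basic}) and (\ref{vt}) give
$$|T_0(\chi,\nabla\chi,\nabla^2\chi)|_8\le CM_1\eps,\qquad|\nabla\chi_t|_8\le CM_2\eps .$$
The constants $C$ do not depend on the $M_j$. Choosing successively $M_1,M_2,M_3$ and $\tau=\tau_0$, we obtain a map from $\mathcal C$ to itself.

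This map is continuous. Indeed, along a convergent sequence, $\kappa,\rho,u,B$ converge locally uniformly, and $\dv u$ is bounded. The function $F$ converges weakly-$*$, because it is affine in $(\hat\eta_t,\nabla\hat\eta_t,\nabla^2\hat\eta)$ with coefficients that converge locally uniformly. The equation for $q$ passes to the limit in the form $\partial_tq+\dv(qu)=F+q\dv u$. Here $\dv u$ converges only weakly, but $q$ converges strongly in $C([0,\tau];H^{-1}_{loc})$ and $\dv u=\dv(\hat T^\nu\nabla\hat T)$ is bounded in $L^\infty_tW^{1,\infty}_{loc}$ if we add to the definition of $\mathcal C$ the bound $|T_0\kappa_0\nabla\Delta\hat\eta|_8\le M_4\eps\,$ and work with $W^{1,8}_{loc}$ in place of $W^{1,\infty}_{loc}$. More precisely, it suffices to add the local bound $|\nabla\Delta\hat\eta|_8\le M_4\eps$. This convex, closed condition is reproduced for $M_4$ large, since $\Delta\eta=(\eta_t-B)/\kappa$. It holds for $\eta^0$ for the same reason, and it enters no other estimate. With it, $\dv u$ is bounded in $L^\infty_tH^1_{loc}$, so the product $q\dv u$ passes to the limit. Each of the three linear problems has a unique solution in the class considered, which identifies the limit.

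The Schauder--Tychonoff theorem gives a fixed point. It is a solution with $N\le(M_1+2)\eps$.

\paragraph{Uniqueness} A tilde denotes the difference between two solutions, and $\|\cdot\|_2$ is the norm of $L^2(\Omega)$. Let $\phi=(1+x^2)^{-1/2}$ and $\varpi=\rho q$. Let $\varphi$ be the odd solution of $-\Delta\varphi=\phi\tilde\varpi$. By Lemma \ref{ell}, $|\nabla\varphi|\le C\phi$. Put
$$E_1=\|\phi\tilde\eta\|_2^2+\|\phi r\nabla\tilde\eta\|_2^2,\quad E_2=\|\nabla\varphi\|_2^2,\quad E=E_1+E_2,\quad Z=\|\phi\tilde\eta_t\|_2^2+\|\phi\kappa_0\nabla^2\tilde\eta\|_2^2 .$$

The difference of the equations (\ref{chi}) has a right hand side $f+\dv\vec f$, with
$$|f|+|\vec f|\le C\rho_0(\phi^{-1}|\nabla\varphi|+|\tilde\eta|+|\nabla\tilde\eta|).$$
Lemma \ref{ell} gives $\|\phi\tilde v\|_2^2\le CE$, and then $\|\phi\tilde u\|_2^2\le CE$.

Next, $|\tilde\eta_t-\kappa\Delta\tilde\eta|\le C(|\tilde v|+|\tilde\eta|+|\nabla\tilde\eta|)$. Multiply this equation by $\phi^2\tilde\eta-\dv(\phi^2\kappa_0\nabla\tilde\eta)$. Since $r\le C/\phi$, we obtain $E_1'+cZ\le CE$.

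Finally $\varpi_t+\dv(\varpi u)=\rho F$. We write $\rho F=F_0+F_1\cdot\nabla\eta_t$, where $F_1$ is bounded, $|\nabla F_1|_8\le C$, and
$$|\tilde F_0|+|\tilde F_1|\le C\big(|\tilde v|+|\tilde\eta|+|\tilde\eta_t|+T_0|\nabla\tilde\eta|+T_0|\nabla^2\tilde\eta|\big).$$
Multiplication by $F_1$ and by $u_1\phi'/\phi$ is bounded on $H^1$. Multiply the difference of the equations by $\phi\varphi$, and integrate by parts in the terms containing $\nabla\tilde\eta_t$ and $\Delta\varphi$. This gives
$$E_2'\le C\int|\nabla u||\nabla\varphi|^2+CE_2^{1/2}(E+Z)^{1/2} .$$

Since $\Delta\chi$ and $\nabla(u-v)$ are bounded, the Calder\'on--Zygmund inequality gives $|\nabla u|_p\le Cp$ for all $p\ge2$. By H\"older's inequality on the sets $\Omega_j$ and $|\nabla\varphi|\le C\phi$, the integral is at most $CpE_2^{1-1/p}$. As $E$ is bounded, we arrive at $E'\le CpE^{1-1/p}$ with $E(0)=0$. Hence $E(t)\le(Ct)^p$ for all $p$. So $E=0$ for $t<1/C$, and then for all $t$ by iteration. Proposition \ref{loc} is proven. $\Box$

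\end{document}
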